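\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\modulus}{mod}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\f}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}[1]{\medskip\noindent\emph{#1.}}

\title[Thurston's theorem for sequences and semigroups]{Thurston's theorem for sequences and semigroups of branched covers}
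\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Thurston's characterization of rational maps, in the setting of the Nielsen--Thurston \"Ubertheorem of Belk, Margalit, and Winarski, from one branched cover to sequences, stationary random sequences, and finitely generated semigroups of branched covers. Outside the exceptional cases, a holomorphic realization exists exactly when pullback shrinks labeled multicurves at an exponential rate. With four marked points a semigroup can be tested one element at a time. We show that in general it cannot.
\end{abstract}

\maketitle

\section{Introduction}

This paper proves a non-autonomous form of Thurston's characterization of rational maps \cite{DH}. Belk, Margalit, and Winarski \cite{BMW} combined that characterization with the Nielsen--Thurston classification into a single statement, the \"Ubertheorem, which governs the iterates of one branched cover of a marked surface. Here the map is allowed to change at every step. We give a necessary and sufficient topological condition for the whole sequence to be holomorphic, and a topological formula for the speed at which Thurston's iteration escapes.

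Throughout, $\Sigma=(S,P)$ is a closed oriented surface with a finite set of marked points. We assume that $S\setminus P$ has negative Euler characteristic and is not a pair of pants. As in \cite{BMW}, a \emph{dynamical branched cover} is an orientation-preserving branched cover $f\colon S\to S$ such that $P$ contains $f(P)$ and the critical values. We consider these up to precomposition with homeomorphisms isotopic to the identity rel $P$. Each one has a pullback map $\sigma_f$ on $\Teich(\Sigma)$, which does not expand the Teichm\"uller metric $d$. We fix a base point $o\in\Teich(\Sigma)$.

\subsection{The \"Ubertheorem}
A \emph{curve} is an isotopy class of essential simple closed curves in $S\setminus P$. A \emph{labeled multicurve} is a formal sum $\Gamma=\sum m_\gamma\gamma$ of disjoint curves with positive coefficients. Pullback of labeled multicurves is the linear extension of
\[
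f^*\gamma=\sum_\delta\frac{1}{\deg(f|\delta)}\,\delta ,
\]
where $\delta$ runs over the essential components of $f^{-1}(\gamma)$. We have $(f\circ g)^*=g^*\circ f^*$ and $\sigma_{f\circ g}=\sigma_g\circ\sigma_f$. The map $f$ is \emph{holomorphic} if $\sigma_f$ has a fixed point, and \emph{strongly reducible} if $f^*\Gamma\geq\Gamma$ for some $\Gamma\neq0$. It is \emph{exceptional} if $\deg f>1$ and either $S=T^2$ or $f$ has the $(2,2,2,2)$-orbifold.

According to the \"Ubertheorem, every $f$ is holomorphic, strongly reducible, or pseudo-Anosov. If $f$ is neither a homeomorphism nor exceptional, then exactly one of the first two alternatives holds, and a fixed point of $\sigma_f$ is unique.

\subsection{Sequences of branched covers}
Let $\f=(f_k)_{k\in\Z}$ be a sequence of dynamical branched covers of $\Sigma$. Its \emph{blocks} are the compositions $f_{k,l}=f_k\circ\cdots\circ f_{l-1}$. This block has \emph{length} $l-k$, and we denote its pullback map by $\sigma_{k,l}$. A \emph{realization} of $\f$ is a sequence $(X_k)$ in $\Teich(\Sigma)$ with $X_{k+1}=\sigma_{f_k}(X_k)$. Equivalently, each $f_k$ is homotopic to a holomorphic map $X_{k+1}\to X_k$. We call $\f$ \emph{holomorphic} if it has a realization that is bounded in $\Teich(\Sigma)$.

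\p{Obstructions} Under a general sequence a multicurve need never return to itself, so we compare it with its pullbacks by size. Fix a finite set $\A$ of curves that fills $\Sigma$, and put
\[
|\gamma|=\sum_{\alpha\in\A}i(\gamma,\alpha),\qquad
\|\Gamma\|=\sum m_\gamma|\gamma|^2,\qquad
\|f\|=\sup_\gamma\frac{\|f^*\gamma\|}{|\gamma|^2}.
\]
The number $\|f\|$ is finite by Proposition~\ref{prop:shrink}, and $\|f\circ g\|\leq\|f\|\,\|g\|$. If $\f$ takes finitely many values, subadditivity gives the limits
\[
\rho(\f)=\lim_{n\to\infty}\max_k\|f_{k,k+n}\|^{1/n}
\qquad\text{and}\qquad
\tau(\f)=\lim_{n\to\infty}\frac1n\max_k d\bigl(o,\sigma_{k,k+n}(o)\bigr).
\]
They do not depend on $\A$ or $o$. We call $\f$ \emph{obstructed} if $\rho(\f)\geq1$. This says that for every $n$ there are a block $g$ of length $n$ and curves $\gamma$ for which
\[
\frac{1}{|\gamma|^2}\sum_{\delta\subset g^{-1}(\gamma)}\frac{|\delta|^2}{\deg(g|\delta)}
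\]
is at least $1$ or is arbitrarily close to $1$. The condition involves only intersection numbers and degrees.

\p{Exceptional sequences} Call $g$ \emph{Euclidean} if $S=T^2$, or if $S=S^2$, all critical points of $g$ are simple, and $g^{-1}(Q)=Q'\sqcup\Crit(g)$ for some four-point sets $Q,Q'\subseteq P$. A sequence is \emph{exceptional} if it has arbitrarily long blocks that are homeomorphisms or Euclidean. By Proposition~\ref{prop:contract}, the constant sequence $f$ is exceptional exactly when $f$ is a homeomorphism or an exceptional map.

\begin{theorem}\label{thm:main}
Let $\f$ be a sequence of dynamical branched covers of $\Sigma$ that takes finitely many values. Then $\f$ is
\begin{enumerate}
\item holomorphic, or
\item obstructed.
\end{enumerate}
If $\f$ is not exceptional, the two types are exclusive. In that case a sequence of type (1) has a unique bounded realization $(X_k)$, and for every $Y$ the distance $d(\sigma_{k,l}(Y),X_l)$ decays exponentially in $l-k$.

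Whether or not $\f$ is exceptional,
\[
\tau(\f)=\tfrac12\log\max\{1,\rho(\f)\}.
\]
\end{theorem}

For a constant non-exceptional sequence, uniqueness makes the bounded realization a fixed point. So type (1) is the holomorphic type of the \"Ubertheorem, and that theorem identifies type (2) with strong reducibility. We do not reprove this last identification.

\p{Random sequences} In the second version of the theorem there may be infinitely many maps, of unbounded degree. Let $(f_k)$ be a stationary ergodic random sequence with $\mathbb E\,d(o,\sigma_{f_0}(o))<\infty$. By Kingman's theorem and Proposition~\ref{prop:shrink}, the limits
\[
\bar\rho=\lim\|f_{0,n}\|^{1/n}\qquad\text{and}\qquad\bar\tau=\lim\tfrac1n\,d(o,\sigma_{0,n}(o))
\]
exist and are constant almost surely. A random realization $(X_k)$ is \emph{stationary} if the process $(f_k,X_k)$ is stationary.

\begin{theorem}\label{thm:random}
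For such a random sequence, $\bar\tau=\frac12\log\max\{1,\bar\rho\}$. Suppose that, with positive probability, some block is neither a homeomorphism nor Euclidean. Then a stationary realization exists if and only if $\bar\rho<1$. It is unique, and almost surely $X_l=\lim_{k\to-\infty}\sigma_{k,l}(o)$.
\end{theorem}

\subsection{Semigroups}
Call a semigroup of dynamical branched covers \emph{holomorphic} if its orbits in $\Teich(\Sigma)$ are bounded. Then all sequences of its elements have realizations in one compact set.

\begin{corollary}\label{cor:semigroup}
Let $G$ be a finitely generated semigroup of dynamical branched covers of $\Sigma$ with no exceptional element. Then
\begin{enumerate}
\item $G$ is holomorphic,
\item $G$ contains a reducible homeomorphism of infinite order, or elements $g$ of arbitrarily large degree with $\|g\|\geq1$, or
\item $G$ contains a pseudo-Anosov homeomorphism.
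\end{enumerate}
Type (1) excludes the other two, and in type (1) we have $\|g\|\to0$ as $\deg g\to\infty$.
\end{corollary}

A group of periodic mapping classes is finite. One would like the same principle here, namely that $G$ is holomorphic as soon as each of its elements is. The \"Ubertheorem alone would then classify semigroups. This holds for four marked points and fails in general.

\begin{theorem}\label{thm:elements}
Consider finitely generated semigroups $G$ of dynamical branched covers of $(S^2,P)$ with no exceptional element.
\begin{enumerate}
\item If $|P|=4$, then $G$ is holomorphic if and only if every element of $G$ is holomorphic.
\item For some $P$ there is a $G$ that is not holomorphic, although every element of $G$ is holomorphic and none is strongly reducible.
\end{enumerate}
\end{theorem}

In particular, ``obstructed'' cannot be replaced in Theorem~\ref{thm:main} by ``has a strongly reducible block.'' The set $P$ in our example is very large, and the eigenvalues of its elements on invariant multicurves accumulate at $1$. For $|P|\geq5$ we have not been able to decide whether $G$ must be holomorphic when all such eigenvalues are exponentially small in the word length.

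\p{The strategy} The proofs in \cite{DH,BMW} rely on the fact that a multicurve that is very short at one step of the iteration is still short at the next few steps, so that it gives rise to a stable multicurve. This fails when the map varies. We study the pullback map at infinity instead. Our main estimate, Proposition~\ref{prop:infinity}, says that
\[
\limsup_{X\to\infty}\bigl(d(o,\sigma_g(X))-d(o,X)\bigr)\leq\tfrac12\log\|g\|+C,
\]
with a constant $C$ that does not depend on $g$ or on its degree. If $\rho(\f)<1$, long blocks therefore map a large ball into itself.

\p{Comparison to earlier work} Thurston's theorem has been extended to other kinds of single maps, for example to subhyperbolic maps by Cui and Tan \cite{CT} and to entire maps by van Strien \cite{vS}. Non-autonomous polynomial dynamics was studied combinatorially by Sester \cite{Sester} and Nekrashevych \cite{Nek}. We know of no earlier realization criterion for general sequences or semigroups of branched covers.

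The closest statement in spirit is D.~Thurston's positive characterization \cite{DT}. It detects rationality of a single map of hyperbolic type by the contraction of an energy of elastic graphs. For homeomorphisms our formulas for $\tau$ and $\bar\tau$ follow from Kerckhoff's distance formula \cite{Ker}; see Karlsson \cite{Kar} for random products of mapping classes. Kahn and Park \cite{KP} study rays along which forgetting punctures loses a bounded amount of distance. They also show that limit measures of curve orbits of a rational map give no mass to recurrent foliations, and Section~\ref{sec:four} uses an argument of that kind.

\subsection{Overview of the paper}
Section~\ref{sec:contract} determines when a composition strictly contracts Teichm\"uller space. Section~\ref{sec:shrink} bounds $\|g\|$ in terms of $\sigma_g$, and Section~\ref{sec:infinity} bounds $\sigma_g$ in terms of $\|g\|$. These are combined in Section~\ref{sec:proof} to give Theorems~\ref{thm:main} and~\ref{thm:random} and Corollary~\ref{cor:semigroup}. Sections~\ref{sec:four} and~\ref{sec:example} prove the two parts of Theorem~\ref{thm:elements}. The matrices needed for the example are constructed in Appendix~\ref{sec:matrices}.

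\section{Euclidean maps and contraction}\label{sec:contract}

This section adapts the contraction argument of \cite[Proposition 3.3]{DH} to compositions of different maps.

\p{The derivative of the pullback map} The cotangent space of $\Teich(\Sigma)$ at $X$ consists of the quadratic differentials that are holomorphic except for simple poles in $P$. It carries the norm $\|q\|_1=\int|q|$. The coderivative of $\sigma_g$ at $X$ is the pushforward $g_*$ under the holomorphic map $g\colon\sigma_g(X)\to X$. Its norm $\|d\sigma_g\|_X$ is continuous in $X$ and at most $1$. If $\|g_*q\|_1=\|q\|_1$, then $g^*g_*q=(\deg g)\,q$. See \cite{DH} for these facts.

Call $g$ \emph{contracting} if $\|d\sigma_g\|_X<1$ for all $X$. Closed balls in $\Teich(\Sigma)$ are compact, so the pullback map of a contracting $g$ has Lipschitz constant less than $1$ on each bounded set.

\begin{proposition}\label{prop:contract}
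Let $g_1,\dots,g_r$ be dynamical branched covers of $(S^2,P)$, and let $g=g_1\circ\cdots\circ g_r$.
\begin{enumerate}
\item If $g$ is Euclidean, so is every $g_i$. If moreover all $g_i$ have degree greater than $1$ and $r\geq\binom{|P|}{4}$, then some $g_i\circ\cdots\circ g_j$ is exceptional.
\item If no $g_i$ is Euclidean and $r\geq|P|-3$, then $g$ is contracting.
\end{enumerate}
\end{proposition}

\begin{proof}
Pull back a complex structure so that all $g_i$ are holomorphic. A nonzero quadratic differential on the sphere has four more poles than zeros. At a point of local degree $e$, a differential of order $n$ pulls back to one of order $e(n+2)-2$. Hence a map is Euclidean if and only if it pulls back some zero-free cotangent vector to another zero-free cotangent vector.

Suppose that $g$ is Euclidean, with $q_0$ and $g^*q_0$ zero-free, and put $q_i=g_i^*q_{i-1}$. Each $q_i$ is zero-free, because zeros pull back to zeros. It is a multiple of a pushforward of $q_r$, so its four poles form a subset $Q_i$ of $P$. Thus every $h=g_i\circ\cdots\circ g_j$ is Euclidean. If $r\geq\binom{|P|}4$, we can choose $i\leq j$ with $Q_{i-1}=Q_j=Q$. Then $h^{-n}(Q)\subseteq Q\cup\Crit(h^n)$ for all $n$, so $h$ is exceptional by \cite[Proposition 2.1]{BMW}.

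For (2), suppose that $\|g_*q_r\|_1=\|q_r\|_1\neq0$, and put $q_{i-1}=(g_i)_*q_i$. No norm is lost at any step, so $q_i$ is a multiple of $g_i^*q_{i-1}$. Let $z_i$ be the number of zeros of $q_i$, with multiplicity. Since $g_i$ is not Euclidean, $\deg g_i\geq2$, and so $z_i\geq2z_{i-1}$. For the same reason $z_{i-1}$ and $z_i$ are not both zero. Hence $z_i>z_{i-1}$, and $r\leq z_r\leq|P|-4$.
\end{proof}

\section{Pullback shrinks labeled multicurves}\label{sec:shrink}

Next we show that contraction of the pullback map forces $\|g\|$ to be small. This will give the exclusivity statements.

\begin{proposition}\label{prop:shrink}
There is a constant $C_1$, depending only on $\Sigma$, $o$, and $\A$, with the following property. If $g_1,\dots,g_r$ are dynamical branched covers and $X_i=\sigma_{g_i}(X_{i-1})$, then
\[
\|g_1\circ\cdots\circ g_r\|\leq C_1\,e^{2d(o,X_0)+2d(o,X_r)}\prod_{i=1}^r\frac{1+\|d\sigma_{g_i}\|_{X_{i-1}}}{2}.
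\]
In particular, $\|g\|\leq C_1e^{2d(o,\sigma_g(o))}$ for every $g$.
\end{proposition}

\p{Sizes and lengths} For a quadratic differential $q$, let $\F^h_q$ and $\F^v_q$ be its horizontal and vertical measured foliations. Let $\ell_q(\gamma)$ be the infimal $q$-length of a representative of $\gamma$. Write $\Ext_X(\gamma)$ for extremal length. It is the reciprocal of the largest modulus of an annulus with core $\gamma$, and it is at least $\ell_q(\gamma)^2$ when $q$ has unit area. The function $X\mapsto\frac12\log\Ext_X(\gamma)$ is $1$-Lipschitz. We also use that a closed curve transverse to a measured foliation realizes its intersection number with that foliation \cite[Expos\'e 5]{FLP}.

\begin{lemma}\label{lem:sizes}
There is a constant $C_0\geq1$ such that
\[
|\gamma|\leq C_0\,\ell_q(\gamma),\qquad
\Ext_o(\gamma)\leq C_0^2|\gamma|^2,\qquad
e^{2d(o,Y)}\leq C_0^2\max_{\alpha\in\A}\Ext_Y(\alpha)
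\]
for every curve $\gamma$, every unit-area $q$ on $o$, and every $Y\in\Teich(\Sigma)$.
\end{lemma}

\begin{proof}
The functions $|\cdot|$, $\sqrt{\Ext_o}$, and $\max\{i(\cdot,\F_q^h),i(\cdot,\F_q^v)\}$ extend to positive continuous homogeneous functions on nonzero measured foliations \cite{Ker}. The last is also continuous in $q$, and it is at most $\ell_q$. The first two inequalities follow by compactness. For the third, let $q$ be the unit-area initial differential of the Teichm\"uller map $o\to Y$. The terminal metric has unit area and gives $\alpha$ length at least $e^{d(o,Y)}i(\alpha,\F^v_q)$. By compactness, $\max_{\alpha\in\A}i(\alpha,\F^v_q)$ is bounded below.
\end{proof}

\p{Extremal length of a labeled multicurve} Let $\Gamma=\sum m_\gamma\gamma$ be nonzero. By the theorem of Jenkins and Strebel \cite[\S21]{Strebel}, there is a unique unit-area differential $\phi$ on $X$ whose horizontal cylinders fill $X$, have the components of $\Gamma$ as cores, and have moduli $m_\gamma/N$ for some $N>0$. Put $N_X(\Gamma)=N$ and $N_X(0)=0$. Adding the areas of the cylinders gives
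\begin{equation}\label{eq:N}
N_X(\Gamma)=\sum m_\gamma\,\ell_\phi(\gamma)^2.
\end{equation}
It follows that $\max_\gamma m_\gamma\Ext_X(\gamma)\leq N_X(\Gamma)\leq\sum_\gamma m_\gamma\Ext_X(\gamma)$. A multicurve has a bounded number of components, so Lemma~\ref{lem:sizes} gives a constant $C$ with
\begin{equation}\label{eq:compare}
C^{-1}e^{-2d(o,X)}\|\Gamma\|\leq N_X(\Gamma)\leq Ce^{2d(o,X)}\|\Gamma\|.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:shrink}]
By \eqref{eq:compare}, it is enough to prove for $Y=\sigma_g(X)$ that
\begin{equation}\label{eq:shrink}
N_Y(g^*\Gamma)\leq\frac{1+\|d\sigma_g\|_X}{2}\,N_X(\Gamma).
\end{equation}
We may assume $g^*\Gamma\neq0$. Let $\phi$ and $\psi$ be the differentials of $\Gamma$ on $X$ and of $g^*\Gamma$ on $Y$, and write $\psi=u\,g^*\phi$.

Let $A$ be a component of the preimage of a cylinder of $\phi$, with essential core $\delta$. Use a natural coordinate $x+iy$ of $g^*\phi$ on $A$. Along every horizontal circle,
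\[
\int|\Re\sqrt u|\,dx\geq i(\delta,\F^v_\psi)=\ell_\psi(\delta).
\]
Integrating in $y$ and applying the Cauchy--Schwarz inequality, we get
\[
\modulus(A)\,\ell_\psi(\delta)^2\leq\int_A(\Re\sqrt u)^2\,|g^*\phi|=\frac12\int_A(|u|+\Re u)\,|g^*\phi|.
\]
If $A$ lies over the cylinder of $\gamma$, its modulus is $m_\gamma/(N_X(\Gamma)\deg(g|A))$. By \eqref{eq:N}, the left sides therefore sum to $N_Y(g^*\Gamma)/N_X(\Gamma)$. The last integrand is nonnegative on all of $Y$, so the right sides sum to at most
\[
\frac12\Bigl(1+\Re\int_Xg_*\psi\,\frac{\bar\phi}{|\phi|}\Bigr)\leq\frac{1+\|g_*\psi\|_1}{2}.\qedhere
\]
\end{proof}

\section{The pullback map at infinity}\label{sec:infinity}

We come to the main estimate. For $R\geq0$ define
\[
e_R(g)=\max\{d(o,\sigma_g(X)):d(o,X)\leq R\}-R.
\]
Since $\sigma_g$ is non-expanding and $\Teich(\Sigma)$ is geodesic, $e_R(g)$ is non-increasing in $R$, and
\begin{equation}\label{eq:step}
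d(o,\sigma_g(X))\leq\max\{R,d(o,X)\}+e_R(g)\quad\text{for all }X.
\end{equation}
Let $e_\infty(g)\in[-\infty,\infty)$ be the limit as $R\to\infty$.

\begin{proposition}\label{prop:infinity}
There is a constant $C_2$, depending only on $\Sigma$, $o$, and $\A$, such that every dynamical branched cover $g$ satisfies
\[
e_\infty(g)\leq\tfrac12\log\|g\|+C_2.
\]
\end{proposition}

The proof uses the following three known results.

\p{Two derivative formulas} Earle \cite{Earle} proved that $d(o,\cdot)$ is $C^1$ away from $o$. Its differential at $X$ is $\mu\mapsto\Re\int\mu q$, where $q$ is the unit-area terminal differential of the Teichm\"uller map $o\to X$. Gardiner \cite{Gardiner} proved that $Y\mapsto\frac12\log\Ext_Y(\alpha)$ is differentiable. Its differential is $\mu\mapsto\Re\int\mu\psi$, where $\psi$ is the unit-area differential on $Y$ consisting of one horizontal cylinder with core $\alpha$.

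\p{Large cylinders} There is a constant $c\in(0,1)$, depending only on $\Sigma$, such that every unit-area quadratic differential has an embedded flat cylinder, in some direction, that avoids $P$ and the zeros and has area at least $c$ and circumference at most $1/c$. Indeed, Vorobets \cite[Theorem 1.3]{Vor} proved that a translation surface of area $a$ whose singular points have total angle $2\pi m$ has a cylinder of area at least $a/m$ and circumference at most $2^{2^{4m}}\sqrt a$. Apply this to a component of the orientation double cover, declaring the preimages of $P$ and of the zeros to be singular. The cylinder projects injectively, since a deck involution preserving it would have a fixed point inside it.

\p{Idea of the proof} If $e_\infty(g)$ is finite, then $\sigma_g$ loses almost no length far out along certain geodesics. There a cylinder of the Teichm\"uller differential lifts to annuli that are almost flat for an extremal differential upstairs. The lifts of its core curve are then taut, and we can read off their intersection numbers.

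\begin{proof}[Proof of Proposition~\ref{prop:infinity}]
For $\alpha\in\A$ put
\[
\Phi(X)=\tfrac12\log\Ext_{\sigma_g(X)}(\alpha),\qquad M(R)=\max\{\Phi(X):d(o,X)\leq R\}-R.
\]
The function $\Phi$ is $1$-Lipschitz, so $M$ is $1$-Lipschitz and non-increasing. By Lemma~\ref{lem:sizes}, it suffices to bound $M(\infty)$ by $\frac12\log\|g\|$ plus a constant, for each $\alpha$. We may assume that $M(\infty)$ is finite. Then there are arbitrarily large $T$ at which $M$ is differentiable with $M'(T)\geq-\frac12$. We let $T\to\infty$ through these values with $g$ fixed, and $o(1)$ refers to this limit.

\p{Step 1: an extremal ray} Let $X_T$ be a point where $M(T)$ is attained. We have $d(o,X_T)=T$, since otherwise $M'(T)=-1$. Let $(X_t)_{t\geq0}$ be the ray from $o$ through $X_T$. It is given by unit-area differentials $q_t$ on one underlying surface, with natural coordinates $e^tx+ie^{-t}y$. The area element $dA=|g^*q_t|$ does not depend on $t$.

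Let $\psi_t$ be the unit-area one-cylinder differential of $\alpha$ on $\sigma_g(X_t)$. Its cylinder has circumference $e^{\Phi(X_t)}$ and height $e^{-\Phi(X_t)}$. Write $\psi_t=u_t\,g^*q_t$. Then $\int|u_t|\,dA=1$, and Gardiner's formula gives
\begin{equation}\label{eq:derivative}
\frac{d}{dt}\Phi(X_t)=\int\Re u_t\,dA.
\end{equation}
The point $X_T$ maximizes $\Phi$ on a sphere about $o$. By the two derivative formulas and Lagrange multipliers, $g_*\psi_T=\lambda q_T$ for a real number $\lambda$. Since $\Phi(X_t)-t\leq M(t)$ with equality at $T$, we have $\lambda-1=M'(T)$, so $\lambda\geq\frac12$. Thus every measurable $E\subseteq S$ satisfies
\begin{equation}\label{eq:massT}
\int_{g^{-1}(E)}|u_T|\,dA\geq\int_E|g_*\psi_T|\geq\tfrac12\area(E).
\end{equation}

\p{Step 2: a steep cylinder} Let $Z$ be a cylinder of $q_T$ with area at least $c$ and circumference at most $1/c$, and let $\gamma$ be its core. It is a cylinder of the same area for every $q_t$. The horizontal and vertical components of its circumference at time $t$ have the form $e^th$ and $e^{-t}v$.

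We have $h\leq e^{-T}/c$, and $h^2+v^2\geq C_0^{-2}$ by Lemma~\ref{lem:sizes}. Therefore
\[
t_0=\min\{T,\tfrac12\log(v/h)\}
\]
tends to infinity with $T$. The circumference at time $t_0$ is at most the circumference at time $T$. So at all times in $[t_0-1,t_0]$ the circumference is at most $3/c$, and the core makes an angle of at least $\pi/4$ with the horizontal.

Put $\eps=M(t_0-1)-M(T)+1/T$, so that $\eps\to0$. On $[t_0-1,T]$ the non-increasing function $\Phi(X_t)-t$ takes values in $[M(T),M(T)+\eps]$. By \eqref{eq:derivative} and the mean value theorem, there is an $s\in[t_0-1,t_0]$ with $\int\Re u_s\,dA\geq1-\eps$. Write $u=u_s$. Since $\bigl|u-|u|\bigr|^2=2|u|(|u|-\Re u)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:aligned}
\int\bigl|u-|u|\bigr|\,dA\leq\sqrt{2\eps}.
\end{equation}

\p{Step 3: comparing the times $s$ and $T$} A closed trajectory $\beta$ of $\psi_s$ is homotopic to $\alpha$, so its $\psi_T$-length is at least $e^{\Phi(X_T)}$. The length element of $g^*q_T$ is at most $e^{T-s}$ times that of $g^*q_s$. Hence
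\[
\int_\beta|u_T/u|^{1/2}\,|\psi_s|^{1/2}\geq e^{\Phi(X_T)-T+s}.
\]
Integrating over the height of the cylinder of $\psi_s$ gives
\[
\int|u_Tu|^{1/2}\,dA\geq e^{(\Phi(X_T)-T)-(\Phi(X_s)-s)}\geq e^{-\eps}.
\]
The unit vectors $|u_T|^{1/2}$ and $|u|^{1/2}$ of $L^2(dA)$ are therefore within $\sqrt{2\eps}$ of each other. With \eqref{eq:massT}, this shows that
\begin{equation}\label{eq:mass}
\int_{g^{-1}(E)}|u|\,dA\geq\tfrac12\area(E)-2\sqrt{2\eps}
\end{equation}
for every measurable $E$.

\p{Step 4: a good subcylinder} From now on we work at time $s$. Let $\ell$ be the circumference of $Z$. The modulus of $Z$ is at least $m_0=c^3/9$. Cut $Z$ along closed geodesics into congruent cylinders with modulus in $[m_0,2m_0]$. Call such a cylinder $B$ \emph{good} if
\[
\int_{g^{-1}(B)}\bigl|u-|u|\bigr|\,dA\leq\eps^{1/4}\area(B).
\]
By \eqref{eq:aligned}, the others have total area $o(1)$. Apply \eqref{eq:mass} to the union of the middle thirds of the good cylinders. The right side is at least $c/6-o(1)$. As $\area(Z)\leq1$, for large $T$ there is a good $B$ whose middle third $B'$ satisfies
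\begin{equation}\label{eq:third}
\int_{g^{-1}(B')}|u|\,dA\geq\frac c7\area(B).
\end{equation}

Let $A_j$ be the components of $g^{-1}(B)$ and let $d_j$ be their degrees. After scaling by $1/\ell$, each $A_j$ is a flat cylinder with circumference $d_j\leq\deg g$ and height in $[m_0,2m_0]$. It contains no marked point and no zero of $g^*q_s$, so $u$ is holomorphic on it. Since $B$ is good, the harmonic function $\Im u$ has $L^1$-norm $o(1)$ there. By the interior estimates for harmonic functions, $\Im u$ and $u'$ are uniformly $o(1)$ on the middle third of $A_j$. So $u=a_j+o(1)$ on the middle third, for a real number $a_j$. Using goodness again, we may take $a_j\geq0$.

Now \eqref{eq:third} gives $\sum a_jd_j\geq3c/7-o(1)$. Discard the indices with $a_j<c/(7\deg g)$. For large $T$, the remaining ones satisfy
\begin{equation}\label{eq:remaining}
\sum a_jd_j\geq c/4.
\end{equation}

\p{Step 5: intersection numbers} For a remaining index $j$, let $\delta_j$ be the middle circle of $A_j$. Along it we have $\psi_s=a_j(1+o(1))\,g^*q_s$. For $g^*q_s$ this circle is straight, has length $d_j\ell$, and makes an angle of at least $\pi/4$ with the horizontal. So for large $T$ it is transverse to $\F^h_{\psi_s}$, with transverse measure at least $\frac12\sqrt{a_j}\,d_j\ell$. That foliation is the curve $\alpha$ with weight $e^{-\Phi(X_s)}$. Hence
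\[
|\delta_j|\geq i(\delta_j,\alpha)\geq\tfrac12e^{\Phi(X_s)}\sqrt{a_j}\,d_j\ell .
\]
By \eqref{eq:remaining},
\[
\|g^*\gamma\|\geq\sum\frac{|\delta_j|^2}{d_j}\geq\frac c{16}\,e^{2\Phi(X_s)}\ell^2.
\]
On the other hand, $|\gamma|\leq C_0\ell_{q_0}(\gamma)\leq C_0e^s\ell$. Since $\Phi(X_s)-s\geq M(T)\geq M(\infty)$, we conclude that
\[
\|g\|\geq\frac{c}{16C_0^2}\,e^{2M(\infty)}.
\]
The degree of $g$ affected how large $T$ had to be, but it does not enter this constant.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We now assemble the three propositions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $n$, let $a_n=\max_k\|f_{k,k+n}\|$, and let $b$ be a real number greater than $\frac12\log a_n+C_2$. There are finitely many blocks of length $n$. By Proposition~\ref{prop:infinity}, there is an $R$ such that $e_R(g)\leq b$ for all of them. Induction with \eqref{eq:step} gives
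\begin{equation}\label{eq:orbit}
d(o,\sigma_{k,k+jn}(o))\leq R+j\max\{0,b\}\quad\text{for all $k$ and all $j\geq0$}.
\end{equation}

\p{The formula} By \eqref{eq:orbit}, we have $n\tau(\f)\leq\max\{0,\frac12\log a_n+C_2\}$. Dividing by $n$ and letting $n\to\infty$ gives $\tau(\f)\leq\frac12\log\max\{1,\rho(\f)\}$. The reverse inequality follows from the last statement of Proposition~\ref{prop:shrink}.

\p{Existence} Suppose that $\rho(\f)<1$. For large $n$ we may take $b=0$. By \eqref{eq:orbit}, the points $\sigma_{k,l}(o)$ with $k\leq l$ form a bounded set. A diagonal argument gives a sequence $k\to-\infty$ along which $\sigma_{k,l}(o)$ converges for every $l$. The limits form a bounded realization.

\p{Exclusivity} Suppose that $\f$ is not exceptional and has a bounded realization $(X_k)$. Then $S=S^2$, and by Proposition~\ref{prop:contract} there is an $m$ such that every block of length $m$ is contracting. The derivatives of their pullback maps have norm at most some $\theta<1$ at all points $X_k$. Proposition~\ref{prop:shrink} gives $\rho(\f)^m\leq(1+\theta)/2<1$.

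\p{Uniqueness and convergence} Keep these assumptions and fix $Y$. By non-expansion, all the points $\sigma_{k,l}(Y)$ and $X_l$ lie in one bounded set. On this set the blocks of length $m$ contract distances by a uniform factor, which gives exponential convergence. The same argument applied to a second bounded realization, with $k\to-\infty$, shows that it equals $(X_k)$.
\end{proof}

For random sequences, \eqref{eq:step} is the recursion for waiting times in a queue, and we treat it as Loynes did \cite{Loynes}.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Fix $n$ and a real number $b>\frac12\mathbb E\log\|f_{0,n}\|+C_2$. The variables $e_R(f_{0,n})$ are integrable and decrease with $R$. By Proposition~\ref{prop:infinity} and monotone convergence, $\mathbb E\,e_R(f_{0,n})<b$ for some $R$.

There are $n$ ways to cut the sequence into consecutive blocks $g_j$ of length $n$. For each of them the forward averages of $e_R(g_j)$ converge almost surely, by Birkhoff's theorem. By ergodicity, the mean of these $n$ limits is $\mathbb E\,e_R(f_{0,n})$. So almost surely one way of cutting has limit less than $b$. The same holds for backward averages. With $S_{i,j}=e_R(g_i)+\dots+e_R(g_j)$, iterating \eqref{eq:step} gives
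\begin{equation}\label{eq:queue}
d\bigl(o,\sigma_{g_j}\circ\cdots\circ\sigma_{g_i}(X)\bigr)\leq\max\Bigl\{d(o,X)+S_{i,j},\ R+\max_{i\leq l\leq j}S_{l,j}\Bigr\}.
\end{equation}
Letting $j\to\infty$ shows that $n\bar\tau\leq\max\{0,b\}$. Since $\frac1n\mathbb E\log\|f_{0,n}\|\to\log\bar\rho$, the formula for $\bar\tau$ follows as in the previous proof.

Now assume the hypothesis on blocks. By recurrence and Proposition~\ref{prop:contract}, some block is contracting with positive probability. There are countably many dynamical branched covers up to homotopy. So we may fix $m$ and a contracting $g$ such that $f_{0,m}=g$ with positive probability.

Suppose that $\bar\rho<1$, and choose $n$ so that we may take $b<0$. Put $K_l=\{\sigma_{k,l}(o):k\leq l\}$. In \eqref{eq:queue}, with $j$ fixed, $S_{i,j}$ tends to $-\infty$ linearly as $i\to-\infty$. By the moment assumption, an incomplete block starting at time $k$ moves the base point by an amount that is almost surely sublinear in $|k|$. Hence $K_l$ is almost surely bounded.

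Choose $L$ so that, with positive probability, $f_{0,m}=g$ and $K_0$ lies in the ball of radius $L$ about $o$. Let $\theta<1$ be a Lipschitz constant for $\sigma_g$ on this ball. Almost surely, the shifts of this event occur at infinitely many negative times. If $j$ non-overlapping occurrences lie between $k$ and $l$, then $\{\sigma_{k',l}(o):k'\leq k\}$ has diameter at most $2L\theta^j$. So $X_l=\lim_{k\to-\infty}\sigma_{k,l}(o)$ exists, and it is a stationary realization.

If $(X_k')$ is another one, then $d(X_k,X_k')$ is stationary and non-increasing, hence constant in $k$. A positive distance would decrease at an occurrence of $g$. Therefore $X_k=X_k'$.

Conversely, let $(X_k)$ be a stationary realization. For some $L$, the event that $f_{0,m}=g$ and $d(o,X_0)\leq L$ has positive probability. With positive probability, its shifts then occur at a set of times $l$ of positive density. Along these times, Proposition~\ref{prop:shrink} shows that $\|f_{0,l}\|$ decays exponentially. Thus $\bar\rho<1$.
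\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:semigroup}]
A homeomorphism of infinite order is reducible or pseudo-Anosov. Its orbits are unbounded, by proper discontinuity. So suppose that every homeomorphism in $G$ has finite order. Together with the identity these form a torsion subgroup $H$ of the mapping class group. It is finite, because the mapping class group is virtually torsion-free \cite{FM}.

If $G\subseteq H$ we are done. Otherwise $S=S^2$. The elements of degree greater than $1$ form a semigroup, generated by the finitely many maps $h\circ f\circ h'$ with $h,h'\in H$ and $f$ a generator of $G$ of degree greater than $1$. Let $\f$ be a sequence of these maps in which every finite word occurs. It is not exceptional, by Proposition~\ref{prop:contract}. Its blocks are the elements of $G$ of degree greater than $1$, so $G$ is holomorphic if and only if $\f$ is. The length of a block is comparable to the logarithm of its degree. Hence $\|g\|\to0$ as $\deg g\to\infty$ if $\rho(\f)<1$. If $\rho(\f)\geq1$, submultiplicativity gives a block of each length with $\|g\|\geq1$. Now apply Theorem~\ref{thm:main}.
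\end{proof}

\section{Four marked points}\label{sec:four}

In this section $\Sigma$ is the sphere with four marked points. Here an obstruction always closes up to an invariant curve.

\begin{proposition}\label{prop:four}
Let $\f$ be an obstructed sequence of non-Euclidean dynamical branched covers of $\Sigma$ that takes finitely many values. Then some block of $\f$ is strongly reducible.
\end{proposition}

This implies Theorem~\ref{thm:elements}(1). Suppose that every element of $G$ is holomorphic, so that its homeomorphisms have finite order. A Euclidean map of $\Sigma$ of degree greater than $1$ is exceptional, so the sequence in the proof of Corollary~\ref{cor:semigroup} consists of non-Euclidean maps. By the \"Ubertheorem none of its blocks is strongly reducible. Hence it is not obstructed, and $G$ is holomorphic. Conversely, if $G$ is holomorphic, each of its elements is a periodic homeomorphism or has a fixed point by Theorem~\ref{thm:main}.

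\p{Horoballs} Identify $\Teich(\Sigma)$ with $\HH^2$, with the metric scaled by $\frac12$. Curves are the rational boundary points. For $\zeta\in\partial\HH^2$, let $b_\zeta$ be the Busemann function that vanishes at $o$ and decreases toward $\zeta$. For a curve $\gamma$ we have $b_\gamma(X)=\frac12\log(\Ext_X(\gamma)/\Ext_o(\gamma))$.

Let $D=\max_kd(o,\sigma_{f_k}(o))$. An \emph{edge} is a quadruple $(f,\zeta,\zeta',c)$, where $f$ is a value of $\f$ and $c\in[-\infty,D]$, such that
\[
b_{\zeta'}\circ\sigma_f\leq b_\zeta-c.
\]
The edges form a compact space. If $f^*\gamma=m\gamma'$ with $m>0$, put
\[
c(f,\gamma)=\tfrac12\log\bigl(m\Ext_o(\gamma')/\Ext_o(\gamma)\bigr).
\]
Then $(f,\gamma,\gamma',c(f,\gamma))$ is an edge by \eqref{eq:shrink}. This horoball inclusion is used in \cite{CFPP}. We need a converse.

\begin{lemma}\label{lem:edge}
If $(f,\zeta,\zeta',c)$ is an edge with $c>-\infty$, then $\zeta$ and $\zeta'$ are curves, $f^*\zeta$ is a positive multiple of $\zeta'$, and $c\leq c(f,\zeta)$.
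\end{lemma}

\begin{proof}
Let $r$ be the ray from $o$ to $\zeta$. Then
\begin{equation}\label{eq:ray}
b_{\zeta'}(\sigma_f(r(t)))\leq-t-c.
\end{equation}
So the image of $r([0,t])$ has length at least $t+c-D$, and $\int_0^\infty(1-\|d\sigma_f\|_{r(t)})\,dt$ is finite. The map $f$ is contracting by Proposition~\ref{prop:contract}. The function $\|d\sigma_f\|$ is invariant under the finite-index group of pure mapping classes that lift through $f$ to pure mapping classes. It is therefore bounded away from $1$ over each compact subset of moduli space. A ray with irrational endpoint spends infinite time over some compact subset. Hence $\zeta$ is a curve $\gamma$.

Write $f^*\gamma=m\gamma'$, where $\gamma'$ is arbitrary if $m=0$. A suitable power $T_\gamma^N$ of the Dehn twist lifts to $T_{\gamma'}^{Nm}$. Choose upper half-plane coordinates in the domain and the range in which these two Dehn twists act as $z\mapsto z+1$. The imaginary parts are then $1/\Ext(\gamma)$ and $1/\Ext(\gamma')$, and $\sigma_f(z+N)=\sigma_f(z)+Nm$.

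If $m=0$, then $\sigma_f$ descends to a holomorphic map from the punctured disk to $\HH^2$. This extends over the puncture, contradicting \eqref{eq:ray}. So $m>0$. As a function of $e^{2\pi iz/N}$, the map $e^{2\pi i\sigma_f/(Nm)}$ is a self-map of the punctured disk with winding number $1$. It extends with a simple zero, so $\sigma_f(z)=mz+O(1)$ as $\Im z\to\infty$. Thus $\sigma_f(r(t))\to\gamma'$ and $b_{\gamma'}(\sigma_f(r(t)))+t\to-c(f,\gamma)$. Comparing with \eqref{eq:ray} gives $\zeta'=\gamma'$ and $c\leq c(f,\gamma)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:four}]
Let $\Omega$ be the compact space of infinite edge paths $(g_k,\zeta_k,\zeta_{k+1},c_k)_{k\geq0}$ such that every finite piece of $(g_k)$ occurs in $\f$. For each $n$ there are a block $g$ of length $n$ and a curve $\gamma$ with $\|g^*\gamma\|\geq\frac12|\gamma|^2$. The successive pullbacks of $\gamma$ give a path of $n$ edges. By Lemma~\ref{lem:sizes}, the sum $c_0+\dots+c_{n-1}$ is bounded below independently of $n$. Extend the path to a point of $\Omega$ using edges with $c=-\infty$, and take the uniform measure on its first $n$ shifts.

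A limit $\nu$ of these measures is shift-invariant. It satisfies $\int c_0\,d\nu\geq0$, because $c_0$ is upper semicontinuous and bounded above. Passing to an ergodic component, we may assume that $\nu$ is ergodic. Almost surely all $c_k$ are finite, so all $\zeta_k$ are curves by Lemma~\ref{lem:edge}. Choose a curve $\gamma$ with $\nu(\zeta_0=\gamma)>0$, and let $r$ be the first return time to $\gamma$. Kac's formula gives
\[
\int_{\{\zeta_0=\gamma\}}(c_0+\dots+c_{r-1})\,d\nu=\int c_0\,d\nu\geq0.
\]
So some closed path at $\gamma$ has $\sum c_k\geq0$. By Lemma~\ref{lem:edge}, its block $g$ satisfies $g^*\gamma=m\gamma$ with $\frac12\log m=\sum c(g_k,\zeta_k)\geq0$.
\end{proof}

\section{An obstructed semigroup of unobstructed maps}\label{sec:example}

It remains to prove Theorem~\ref{thm:elements}(2). We first realize any positive rational matrix by a branched cover that shrinks all curves outside a fixed multicurve.

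Let $|P|=n+3$. Fix a pants decomposition of $(S^2,P)$ by nested curves $\gamma_1,\dots,\gamma_n$, with pairs of pants $\Pi_0,\dots,\Pi_n$ in order. For a labeled multicurve $\Delta=\sum m_\beta\beta$, put
\[
I(\Delta)=\sum_\beta m_\beta\sum_{i=1}^ni(\beta,\gamma_i)^2.
\]

\begin{proposition}\label{prop:realize}
Let $M$ be an $n\times n$ matrix with positive rational entries. There is a dynamical branched cover $f$ of $(S^2,P)$, with a critical point of local degree at least $3$, such that $f^*\gamma_j=\sum_iM_{ij}\gamma_i$ for all $j$ and $I(f^*\Delta)\leq\frac12I(\Delta)$ for all $\Delta$.
\end{proposition}

\begin{proof}
Write the entries of $M$ with a common denominator $b\geq3$ and numerators at least $2$. Choose an integer $k$ larger than $b$ and all the numerators. By repeatedly halving terms, write each $M_{ij}$ as a sum of exactly $2k$ unit fractions, all at most $1/b$ and one equal to $1/b$.

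Take a path that makes $nk$ round trips from $\Pi_0$ to $\Pi_n$ and back. Divide it into $n$ consecutive stages of $k$ round trips. Stage $i$ crosses $\gamma_j$ exactly $2k$ times. Assign to these crossings, as \emph{degrees}, the denominators in the sum for $M_{ij}$.

Suitable multiples of the polynomials $z^r(1-z)^s$, with $r\geq1$ and $s\geq0$, are branched only over $0,1,\infty$. They provide connected planar covers of a pair of pants with two distinguished boundary circles of any prescribed degrees. The two circles can lie over the same cuff (use the points $0$ and $1$) or over different cuffs (use $0$ and $\infty$). For each visit of the path to a pair of pants, take such a cover that matches the crossings before and after the visit. For the first and last visits, use a power map with one distinguished circle.

Glue these covers into a chain along the distinguished circles. Each remaining boundary circle lies over some $\gamma_j$. Cap it with a cyclic cover of the disk on the other side of $\gamma_j$, branched at one marked point. After filling in the punctures we have a sphere $\tilde S$ and a branched cover $\pi\colon\tilde S\to S^2$ with critical values in $P$. The first piece contains a critical point of local degree at least $b$.

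Choose $n+3$ points of $\pi^{-1}(P)$: two in the first piece, two in the last, and one in each of the $n-1$ pieces where one stage ends and the next begins. Relative to these points, the gluing circles of one stage are parallel. All preimages of the $\gamma_j$ other than the gluing circles are inessential, since they lie in the closed caps. Identify $(S^2,P)$ with this marked sphere by an orientation-preserving homeomorphism that takes $\gamma_i$ to a circle of stage $i$. Then $\pi$ becomes a dynamical branched cover $f$ with $f^*\gamma_j=\sum_iM_{ij}\gamma_i$.

For the last property we count intersections, in the manner of Pilgrim and Tan \cite{PT}. Fix $i$, put a curve $\beta$ in minimal position with $\gamma_i$, and let $\delta$ run over the components of $f^{-1}(\beta)$. There are $2k$ components of $f^{-1}(\gamma_i)$ isotopic to $\gamma_i$, and one of them has degree $b$. These two facts give
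\[
2k\,i(\delta,\gamma_i)\leq\deg(f|\delta)\,i(\beta,\gamma_i)
\qquad\text{and}\qquad
\sum_\delta i(\delta,\gamma_i)\leq b\,i(\beta,\gamma_i).
\]
Therefore
\[
\sum_\delta\frac{i(\delta,\gamma_i)^2}{\deg(f|\delta)}\leq\frac b{2k}\,i(\beta,\gamma_i)^2\leq\frac12\,i(\beta,\gamma_i)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elements}(2)]
Apply Proposition~\ref{prop:realize} to each of the matrices of Proposition~\ref{prop:matrices} below, and let $G$ be generated by the resulting maps. Every $g\in G$ has a critical point that is not simple, so it is not exceptional. It acts on the span of the $\gamma_i$ by a product $M_g$ of the matrices.

Suppose that $g^*\Delta\geq\Delta\neq0$. Then $I(\Delta)\leq I(g^*\Delta)\leq\frac12I(\Delta)$, so $I(\Delta)=0$ and every component of $\Delta$ is one of the $\gamma_i$. It follows that $M_g$ has spectral radius at least $1$, which is false. So $g$ is not strongly reducible, and it is holomorphic by the \"Ubertheorem.

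Applying $g^*$ to a positive eigenvector shows that $\|g\|$ is at least the spectral radius of $M_g$. These spectral radii tend to $1$ along a sequence of longer and longer words. By Corollary~\ref{cor:semigroup}, $G$ is not holomorphic.
\end{proof}

\appendix

\section{Matrices with no extremal product}\label{sec:matrices}

This appendix supplies the matrices used in Section~\ref{sec:example}.

\begin{proposition}\label{prop:matrices}
There is a finite set of square matrices with positive rational entries such that every product of them has spectral radius less than $1$, and the supremum of these spectral radii is $1$.
\end{proposition}

Such a set lacks the finiteness property for the joint spectral radius. Real examples of this failure go back to Bousch and Mairesse \cite{BM}. The question for rational and binary matrices is discussed by Jungers and Blondel \cite{JB}, and a binary example has been constructed by Li; see \cite[Section 5]{survivor}. We claim no novelty for that phenomenon. We need positive entries and a supremum of exactly $1$, so we give a construction. The trace identity below is a ternary analogue of the folding identity for continued fractions \cite{Shallit}.

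\p{A power series for the spectral radius} Let $\omega=e^{2\pi i/3}$. For $j\in\{0,1\}$ and small $y>0$, put $x=y^2$ and
\[
A_j=A_j(y)=\begin{pmatrix}1&-y\omega^{-j}\\ y\omega^j&0\end{pmatrix}.
\]
Let $w\in\{0,1\}^\Z$. For complex $x$ with $|x|\leq\frac18$, the contraction principle shows that the equations
\[
z_i=1-x\,\omega^{w_{i+1}-w_i}/z_{i+1}
\]
have a unique solution with all $|z_i-1|\leq\frac12$, and that it is holomorphic in $x$. The coefficient of $x^r$ in $\log z_0$ depends only on $w_0,\dots,w_r$. Let $p_r(w_0,\dots,w_r)$ be its real part. It is unchanged when the letters $0$ and $1$ are exchanged, and $|p_r|\leq8^r$ by Cauchy's estimate. Let $\kappa(a,b)$ be $1$ if $a=b$ and $-\frac12$ otherwise. Then
\begin{equation}\label{eq:p}
p_1=-\kappa(w_0,w_1),\qquad p_2=-\kappa(w_0,w_2)-\tfrac12\kappa(w_0,w_1).
\end{equation}

For periodic $w$ and $m\geq1$, let $\Lambda^m_x(w)$ be the average over $i$ of
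\[
\sum_{r\geq1}x^rp_r(w_i,w_{i+m},\dots,w_{i+rm}).
\]
This is the mean of $\Lambda^1_x$ over the $m$ subsequences of $w$ with step $m$. The vectors $v_i=(1,y\omega^{w_i}/z_i)^T$ satisfy $A_{w_i}v_{i+1}=z_iv_i$, and $\det A_j=x$. So if $w$ has period $N$, the spectral radius of $A_{w_1}\cdots A_{w_N}$ is $|z_1\cdots z_N|=\exp(N\Lambda^1_x(w))$.

\p{Folded sequences} Call $w$ \emph{folded} on an interval if, on that interval, it equals $0$ on one residue class mod $3$ and equals $1$ on another. If $w$ is folded on $\Z$, let $w'$ be its subsequence on the third class. For periodic folded $w$ we claim that
\begin{equation}\label{eq:fold}
\Lambda^m_x(w)=\tfrac13\Lambda^m_{x^3}(w')\quad\text{whenever }3\nmid m.
\end{equation}
We have $\operatorname{tr}A_j=1$, $\det A_j=x$, and $\operatorname{tr}(A_0A_1)=1+x$. Hence $\operatorname{tr}(A_0^{-1}A_1)=-1$. Let $B_j=CA_j$, where $C$ is $A_0A_1$ or $A_1A_0$. The Cayley--Hamilton theorem gives $\operatorname{tr}B_j=1$ and
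\[
\operatorname{tr}(B_0B_1)=1-x^3\operatorname{tr}(B_0^{-1}B_1)=1+x^3,
\]
and clearly $\det B_j=x^3$. These five invariants of a pair of $2\times2$ matrices determine the traces of all products. So each product of the $B_j$ has the same eigenvalues as the corresponding product of the $A_j(y^3)$. This proves \eqref{eq:fold} for $m=1$. In general, the subsequences of $w$ with step $m$ are folded, and their third classes are the subsequences of $w'$ with step $m$.

\p{An energy} Put $R=3\cdot2^{17}$ and $J=R^3$. Let $\T$ be the set of pairs of positive integers $(a,b)$ with $a\equiv b\not\equiv0\pmod3$ and $a+b\leq R$. Define
\[
\Psi^{a,b}_x=\Lambda_x^a+\Lambda_x^b+\Lambda_x^{a+b},\qquad
E_x=J\,\Psi^{1,1}_x+\sum_{(a,b)\in\T}\Psi^{a,b}_x.
\]
Thus $E_x=\sum_m\Lambda^m_x$, where $m$ runs over a finite list of integers prime to $3$ whose sum is at most $6J$.

Let $\nu_{a,b}$ be the density of the $i$ with $w_i=w_{i+a}=w_{i+a+b}$. The sum of $\kappa$ over the three pairs in a triple of letters is $3$ if the letters agree and $0$ otherwise. So \eqref{eq:p} gives
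\begin{equation}\label{eq:low}
\Psi^{a,b}_x(w)=-3\nu_{a,b}\,x-\bigl(3\nu_{2a,2b}+\tfrac32\nu_{a,b}\bigr)x^2+O(x^3).
\end{equation}
A constant sequence has $0<z_i\leq1-x$, so $E_x\leq-3Jx$. By \eqref{eq:fold}, a nonconstant sequence of period $3$ has $E_x\leq-Jx^3$.

\begin{lemma}\label{lem:negative}
There is an $x_0>0$ such that $E_x(w)<0$ for all periodic $w$ and all $0<x\leq x_0$.
\end{lemma}

\begin{proof}
Put $K=6\cdot2^{12}J$, so that $RJ\geq9K$. Choose $x_0\leq\frac1{16}$ with $3x_0/(R+1)\geq9Kx_0^3$. For a finite or cyclic word $v$, let $H(v)$ be the sum, over the steps $m$ in our list, of all terms $x^rp_r(v_i,\dots,v_{i+rm})$ with $r\geq3$ that fit in $v$. At most $rm$ terms of order $r$ and step $m$ straddle a given gap, and $\sum_{r\geq3}r(8x)^r\leq2^{12}x^3$. So one cut or one join changes $H$ by at most $Kx^3$. For a folded cyclic word, \eqref{eq:fold} shows that $H$ is the length times $E_x$.

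Call three positions a \emph{bad triple} if they have distinct residues mod $3$ and carry the same letter. An interval with no bad triple is folded, since for each letter some class omits that letter.

Divide $[0,L)$ from left to right into intervals on which $w$ is folded, each as long as possible. Say there are $k+1$ of them. Let $U$ be one of the first $k$, and let $t$ be the position just after it. There are two cases.
\begin{enumerate}
\item The window $[t-R,t]$ contains a bad triple.
\item The window contains none. Then it is folded while $U\cup\{t\}$ is not. So $U\supseteq[t-R,t)$, and $U$ and the window are folded by different ordered pairs of classes. These pairs cannot be reverses of each other, so together they involve all three classes. Hence $w$ is nonconstant and $3$-periodic on $[t-R,t)$.
\end{enumerate}
Let $k_1$ and $k_2$ count the two cases. The gaps of a bad triple in a window form a pair in $\T$, and each triple lies in at most $R+1$ windows. By \eqref{eq:low}, the terms of orders $1$ and $2$ contribute at most $-3k_1x/(R+1)+O(1)$ to $LE_x(w)$. Here $O(1)$ is independent of $L$.

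To estimate the other terms, cut the word into its $k+1$ intervals. In case (2), cut off the last $R$ letters and close them into a cyclic word, for which $H\leq-RJx^3$. From what remains of each interval, cut off at most four single letters, so as to leave a concatenation of triples of the form $01j$ or of triples of the form $10j$. In the second situation exchange $0$ and $1$. Join these remainders into one folded cyclic word of length at most $L$. We have made at most $8(k+1)$ cuts and joins.

Let $\eta(x)$ be the maximum of $0$ and the supremum of $E_x$ over periodic sequences. Applying \eqref{eq:fold} to the last word, we get
\begin{align*}
LE_x(w)&\leq\frac L3\,\eta(x^3)-\frac{3k_1x}{R+1}-k_2RJx^3+8kKx^3+O(1)\\
&\leq\frac L3\,\eta(x^3)-kKx^3+O(1).
\end{align*}
Letting $L\to\infty$ gives $\eta(x)\leq\frac13\eta(x^3)$. Since $\eta$ is bounded on $(0,x_0]$, it vanishes there.

If $w$ is not folded on $\Z$, then by periodicity its folded intervals have bounded length. So $k$ grows linearly in $L$, and $E_x(w)<0$. If $w$ is folded, its least period is divisible by $3$, and $w'$ has a smaller least period. Then $E_x(w)=\frac13E_{x^3}(w')<0$ by induction on the period.
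\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:matrices}]
Let $N$ be a common multiple of the steps $m$ in our list. For $v\in\{0,1\}^N$, define
\[
D_v=\bigotimes_m\bigotimes_{c=1}^mA_{v_c}A_{v_{c+m}}\cdots A_{v_{c+N-m}}.
\]
The spectral radius of $D_{v^1}\cdots D_{v^r}$ is $\exp(rNE_x(w))$, where $w$ is the periodic repetition of $v^1\cdots v^r$. For $x\leq x_0$ this is less than $1$, by Lemma~\ref{lem:negative}.

Now let $w$ be obtained from the constant sequence $\mathbf 0$ by applying the substitution $j\mapsto01j$ a total of $k$ times, and take $r=3^k$. By \eqref{eq:fold}, the spectral radius is $\exp(NE_{x^{3^k}}(\mathbf 0))$. This tends to $1$ as $k\to\infty$.

For rational $y$, the map $V\mapsto D_vV\bar D_v^{\,T}$ acts on the $\Q$-vector space of Hermitian matrices over $\Q(\omega)$. Passing to this action squares the spectral radius of every product. At $y=0$, all these maps equal the same idempotent of rank one. Choose a rational basis in which this idempotent has all its entries equal. For small rational $y>0$, the matrices of our maps in this basis are positive and rational.
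\end{proof}

\begin{thebibliography}{99}

\bibitem{BMW} J.~Belk, D.~Margalit, and R.~R. Winarski, \emph{Thurston's theorem and the Nielsen--Thurston classification via Teichm\"uller's theorems}, arXiv preprint, September 2023.

\bibitem{BM} T.~Bousch and J.~Mairesse, \emph{Asymptotic height optimization for topical IFS, Tetris heaps, and the finiteness conjecture}, J. Amer. Math. Soc. 15 (2002), 77--111.

\bibitem{CFPP} J.~W. Cannon, W.~J. Floyd, W.~R. Parry, and K.~M. Pilgrim, \emph{Nearly Euclidean Thurston maps}, Conform. Geom. Dyn. 16 (2012), 209--255.

\bibitem{CT} G.~Cui and L.~Tan, \emph{A characterization of hyperbolic rational maps}, Invent. Math. 183 (2011), 451--516.

\bibitem{DH} A.~Douady and J.~H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993), 263--297.

\bibitem{Earle} C.~J. Earle, \emph{The Teichm\"uller distance is differentiable}, Duke Math. J. 44 (1977), 389--397.

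\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FLP} A.~Fathi, F.~Laudenbach, and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem{Gardiner} F.~P. Gardiner, \emph{Measured foliations and the minimal norm property for quadratic differentials}, Acta Math. 152 (1984), 57--76.

\bibitem{JB} R.~M. Jungers and V.~D. Blondel, \emph{On the finiteness property for rational matrices}, Linear Algebra Appl. 428 (2008), 2283--2295.

\bibitem{KP} J.~Kahn and I.~Park, \emph{Puncture-forgetting maps for measured foliations and applications in Teichm\"uller space and complex dynamics}, arXiv:2607.27552.

\bibitem{Kar} A.~Karlsson, \emph{Two extensions of Thurston's spectral theorem for surface diffeomorphisms}, Bull. Lond. Math. Soc. 46 (2014), 217--226.

\bibitem{Ker} S.~P. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980), 23--41.

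\bibitem{Loynes} R.~M. Loynes, \emph{The stability of a queue with non-independent inter-arrival and service times}, Proc. Cambridge Philos. Soc. 58 (1962), 497--520.

\bibitem{Nek} V.~Nekrashevych, \emph{Combinatorics of polynomial iterations}, in Complex dynamics: families and friends, A K Peters, 2009.

\bibitem{PT} K.~M. Pilgrim and L.~Tan, \emph{Combining rational maps and controlling obstructions}, Ergodic Theory Dynam. Systems 18 (1998), 221--245.

\bibitem{Sester} O.~Sester, \emph{Combinatorial configurations of fibered polynomials}, Ergodic Theory Dynam. Systems 21 (2001), 915--955.

\bibitem{Shallit} J.~Shallit, \emph{Simple continued fractions for some irrational numbers}, J. Number Theory 11 (1979), 209--217.

\bibitem{Strebel} K.~Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem{vS} S.~van Strien, \emph{The Thurston algorithm for general entire maps on the complex plane: existence and uniqueness}, arXiv:2611.27925.

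\bibitem{survivor} \emph{Survivor sets with a time-dependent forbidden word}, arXiv:2612.37324.

\bibitem{DT} D.~P. Thurston, \emph{A positive characterization of rational maps}, Ann. of Math. 192 (2020), 1--46.

\bibitem{Vor} Y.~Vorobets, \emph{Periodic geodesics on translation surfaces}, arXiv:math/0307249.

\end{thebibliography}

\end{document}
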